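\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\wind}{wind}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Growth of the period spectrum]{Growth of the period spectrum of three-dimensional Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the distinct periods of a Reeb flow on a closed connected three-manifold, rather than its periodic orbits. Unless all orbits are closed or there are only two closed orbits, there are at least $ct^{8/5}$ distinct minimal periods up to $t$, and the gaps between consecutive periods tend to zero. For nondegenerate flows there are at least $ct^2/\log t$, so the growth exponent that Hryniewicz conjectured for orbits is already attained by their periods. In particular, a closed Riemannian surface is either Zoll or has at least $ct^{8/5}$ distinct lengths of prime closed geodesics up to $t$. The main step is an exact formula which, in zero entropy, expresses a two-parameter family of periods through one strictly convex function.
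\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{Historical overview}
Every Riemannian two-sphere carries infinitely many closed geodesics, by the work of Bangert \cite{Ban} and Franks \cite{Fr}. Hingston \cite{Hin} showed that at least $ct/\log t$ prime ones have length at most $t$. Albach \cite{Alb} raised the growth exponent to $2$ for every reversible Finsler metric on $S^2$.

A natural setting for these questions is that of Reeb flows on closed connected three-manifolds. Such a flow has either two or infinitely many simple periodic orbits. This was proved for nondegenerate flows in \cite{CDR}, for torsion first Chern class in \cite{CHHL}, and in general in the recent preprints \cite{Bir,Two}. Hryniewicz conjectured that in the second case the growth exponent is at least $2$, see \cite[Section 1]{Alb}. Quadratic growth was obtained under additional hypotheses in \cite{HMS,LWY,Reg}.

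All these results count orbits. The singularities of the wave trace and the values of symplectic spectral invariants are governed by the set of \emph{periods}, and many orbits can share one period. Multiplicities are unbounded on the flat square torus and on every closed hyperbolic surface \cite{Ran}. For a general flow, much less is known about the set of periods. Cristofaro-Gardiner and Mazzucchelli \cite{CM} proved that it lies in one arithmetic progression only if every orbit is closed. Together with the results above, this still allows a sphere with quadratically many closed geodesics whose lengths all lie in two arithmetic progressions. We know of no earlier superlinear bound on the number of periods that holds for all Reeb flows outside the obvious exceptions, or even for all non-Zoll two-spheres.

\subsection*{Main result}
All objects are smooth unless stated otherwise. For a contact form $\lambda$, let $L^t(\lambda)$ be the number of distinct real numbers in $(0,t]$ that are minimal periods of Reeb orbits. We call $\lambda$ nondegenerate if all its periodic orbits, including iterates, are nondegenerate.

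\begin{thm}\label{main}
Let $(Y,\lambda)$ be a closed connected contact three-manifold. Assume that the Reeb flow has at least three simple periodic orbits and at least one non-periodic orbit. Then the following hold.
\begin{enumerate}
\item $\displaystyle\liminf_{t\to\infty}\frac{L^t(\lambda)}{t^{8/5}}>0$.
\item If $\lambda$ is nondegenerate, then $\displaystyle\liminf_{t\to\infty}\frac{L^t(\lambda)\log t}{t^{2}}>0$.
\item For every $\varepsilon>0$ and all sufficiently large $t$, the interval $[t,t+\varepsilon]$ contains a period, not necessarily minimal, of a Reeb orbit.
\end{enumerate}
\end{thm}

If all orbits are closed, then there are only finitely many minimal periods \cite{Wad}. Hence each of (1) and (3) is equivalent to the hypothesis of the theorem.

\begin{cor}\label{surfaces}
Let $F$ be a reversible Finsler metric on a closed connected surface, and assume that some geodesic is not closed. Then there is $c>0$ such that, for all large $t$, the prime closed geodesics have at least $ct^{8/5}$ distinct lengths in $(0,t]$. If $F$ is bumpy, they have at least $ct^2/\log t$. In particular, a closed connected Riemannian surface with $o(t^{8/5})$ distinct prime lengths is Zoll.
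\end{cor}

On the flat square torus $L^t=O(t^2/\sqrt{\log t})$, by Landau's theorem on sums of two squares. So a bound $L^t\ge ct^2$ is false in general. For orbits, as opposed to periods, the proof does give $ct^2$, see Remark \ref{orbits}.

\subsection*{Method}
If the flow has positive topological entropy, it has a horseshoe. The period of an orbit that makes two homoclinic excursions depends on the time between them through the area of a small rectangle, and this produces enough periods.

The main case is that of zero entropy. Starting from a Birkhoff section, we puncture along periodic orbits until a power of the return map is isotopic to a nontrivial product of Dehn twists. We then pass to an annular cover. There we prove that for every reduced fraction $p/q$ in an interval there is a periodic orbit of action exactly $q\beta(p/q)$, where $\beta$ is one strictly convex or concave function (Theorem \ref{formula}). For monotone twist maps such a function is Mather's minimal average action \cite{Mat}. Here there is no monotonicity and no variational principle. We use instead the rotation theory of Le Calvez and Tal \cite{LT}, and the expression of action as an average linking number, which goes back to Fathi and to Gambaudo and Ghys \cite{GG}. The decomposition into level sets that we obtain is modelled on the one found by Franks and Handel in genus zero \cite{FH2}.

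It remains to count the values of $q\beta(p/q)$. An argument in the style of Jarn\'ik \cite{Jar} gives the exponent $8/5$, which corresponds to Sz\'ekely's exponent $4/5$ for distinct distances \cite{Sze}. In the nondegenerate case we use a transverse foliation, the tool of \cite[Section 2]{Alb}, to show that $\beta$ is exponentially close to an affine function on one side of a rational number. This gives the exponent $2$.

The existence of a Birkhoff section for every Reeb flow is taken from the preprint \cite{Bir}. It is not needed where a section is classically known, for instance for positively curved spheres and for strictly convex hypersurfaces in $\R^4$ \cite{HWZ}.

\subsection*{Outlook}
We do not reach the exponent $2$ for degenerate flows, and we do not know whether it holds for them. The loss occurs only in Lemma \ref{count}(1), which uses nothing about $\beta$ beyond strict convexity. The method is also specific to dimension three. Manifolds of higher dimension with finite fundamental group are now known to have infinitely many closed geodesics \cite{OAI,CDZ,Wan}, but we prove nothing about their growth.

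\subsection*{Organization of the paper}
Section \ref{annulus} proves the formula for the actions of annulus maps, and Section \ref{nondeg} refines it in the nondegenerate case. Section \ref{lattice} contains the lattice point estimates, and Section \ref{horse} treats positive entropy. Section \ref{final} assembles these results.

\section{Dynamics of annulus maps}\label{annulus}

\subsection{Rotation numbers}
Let $\T=\R/\Z$. An annulus is a surface $\T\times I$, where $I$ is an interval. Let $h$ be a homeomorphism of an annulus that is isotopic to the identity, and fix a lift $H$ to $\R\times I$. The rotation number $\rho(w)$ is the Birkhoff average, when it exists, of the displacement of $H$ in the first coordinate. For recurrent points and for relatively compact orbits, its value depends on the coordinates only through the direction of $\T$.

We say that a homeomorphism has \emph{zero entropy} if all its invariant Borel probability measures have zero entropy. We write $x\to y$ if, for all neighbourhoods $V$ of $x$ and $W$ of $y$, there is $n\ge1$ with $h^n(V)\cap W\neq\emptyset$. Two points are in the same \emph{Birkhoff class} if they belong to a common finite cycle of this relation.

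\begin{thm}[Le Calvez--Tal \cite{LT}]\label{LT}
Let $h$ be as above, with zero entropy. Let $\Omega$ be the set of nonwandering points whose orbit is relatively compact.
\begin{enumerate}
\item The rotation number is defined and continuous on $\Omega$.
\item Suppose that the annulus is open, and extend $h$ to the sphere obtained by adding its two ends. Two points of $\Omega$ in the same Birkhoff class of the extension have the same rotation number.
\end{enumerate}
\end{thm}

In \cite{LT} these results are stated for open annuli without topological horseshoes. A horseshoe carries a measure of positive entropy. A boundary circle can be removed by attaching a collar on which the map is the product of the boundary map with the identity.

\begin{lem}\label{disc}
Let $g$ be an orientation preserving homeomorphism of $S^2$ fixing two points $a,b$, and fix a lift of $g$ on the annulus $S^2\setminus\{a,b\}$. Let $W$ be a component of an invariant open subset of this annulus. If $a$ and $b$ lie in the same component of $S^2\setminus W$, then all recurrent points of $W$ that have a rotation number have the same one.
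\end{lem}

\begin{proof}
No loop in $W$ winds around the annulus. So a component $\tilde W$ of the preimage of $W$ projects homeomorphically onto $W$. If $W$ contains a recurrent point, then the lift $G$ satisfies $G^n(\tilde W)=\tilde W+p$ for some $n\geq 1$ and $p\in\Z$. A recurrent point of $g$ in $W$ is recurrent for $g^n$, and its lift to $\tilde W$ is recurrent for $G^n-p$. Its rotation number is therefore $p/n$.
\end{proof}

\subsection{The action formula}
In this section and the next, $\bar A$ is a closed annulus with interior $A$, and $h$ is a homeomorphism of $\bar A$ isotopic to the identity. We make the following assumptions.
\begin{itemize}
\item[(A1)] The restriction of $h$ to $A$ is a diffeomorphism. There are a $1$-form $\lambda$ and a nowhere vanishing function $\tau$ on $A$ such that $\omega=d\lambda$ is an area form and $h^*\lambda-\lambda=d\tau$.
\item[(A2)] The map $h$ has zero entropy.
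\item[(A3)] The two boundary circles have different rotation numbers.
\end{itemize}
The total area of $A$ may be infinite. We put $\tau_n=\sum_{i=0}^{n-1}\tau\circ h^i$.

\begin{thm}\label{formula}
There are a compact invariant set $X\subset A$, an open interval $J$, and a nowhere vanishing function $\beta\colon J\to\R$, strictly convex or strictly concave, with the following property. For every reduced fraction $p/q\in J$ there is a point $z\in X$ of least period $q$ and rotation number $p/q$ such that
\[
\tau_q(z)=q\,\beta(p/q).
\]
\end{thm}

The proof occupies the rest of this section. We identify $A$ with $\C\setminus\{0\}$ by a diffeomorphism that makes $\omega$ positive, and we measure rotation counterclockwise. We also regard $h$ as a homeomorphism of $S^2=\C\cup\{\infty\}$ fixing $0$ and $\infty$.

Let $\Omega$ be the nonwandering set of $h$ in $\bar A$. It is compact, and $\rho\colon\Omega\to\R$ is continuous by Theorem \ref{LT}. Let $\cO$ be the union of all invariant open sets with compact closure in $A$. By Poincar\'e recurrence, the recurrent points are dense in $\cO$. In particular $\cO\subset\Omega$.

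\subsection{Level sets of the rotation number}

\begin{lem}\label{flux}
Let $E\subset\C\setminus\{0\}$ be a bounded Borel set that contains a punctured neighbourhood of $0$. Then $\omega(h^n(E)\setminus E)=\omega(E\setminus h^n(E))$ for all $n$.
\end{lem}

\begin{proof}
Since $h$ preserves $\omega$, the difference of the two sides does not change when $E$ is modified on a relatively compact subset of $A$. For a round disc $E$, Stokes' theorem shows that it equals $\int_{\partial E}\big((h^n)^*\lambda-\lambda\big)=0$.
\end{proof}

\begin{lem}\label{inside}
For all but at most two rational numbers $r$ strictly between the boundary rotation numbers, $\rho^{-1}(r)$ is a nonempty compact subset of $\cO$.
\end{lem}

\begin{proof}
The set $\rho^{-1}(r)$ is compact and invariant, and it is contained in $A$. By Lemma \ref{flux}, no iterate of $h$ maps an essential simple closed curve off itself. The Poincar\'e--Birkhoff theorem, in the form due to Ker\'ekj\'art\'o (see \cite{Gui}), therefore gives a periodic point with rotation number $r$.

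We claim that every $z\in A\setminus\cO$ lies in the Birkhoff class of $0$ or of $\infty$. By Theorem \ref{LT}(2), this proves the lemma.

Suppose that neither $0\to z$ nor $\infty\to z$. Then $z$ has an open neighbourhood $V$ such that $V^-=\bigcup_{n\ge0}h^{-n}(V)$ is relatively compact in $A$. For $n\geq 0$, the open set $h^n(V^-)$ contains $V^-$ and has the same finite area, so it lies in $\overline{V^-}$. This gives $z\in\cO$, a contradiction. The same argument applies to $h^{-1}$. Hence $e\to z\to e'$ for some $e,e'\in\{0,\infty\}$.

If $e=e'$ or $e'\to e$, the claim follows. Otherwise we may assume by symmetry that $z\to0$ and that $0\to\infty$ fails. For every small punctured disc $D$ around $0$, the set $E=\bigcup_{n\ge0}h^n(D)$ is then bounded, and $h(E)\subset E$. By Lemma \ref{flux}, $h^{-n}(E)\setminus E$ has zero area, so $h^{-n}(D)\subset\overline E$ for all $n\ge0$. Since $z\to0$, every open neighbourhood of $z$ meets some $h^{-n}(D)$, and therefore meets $E$. Thus $0\to z\to 0$.
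\end{proof}

\begin{defi}
A \emph{ring} is a connected component of a set $\rho^{-1}(r)\subset\Omega$ that is contained in $\cO$.
\end{defi}

\begin{lem}\label{ring}
Every ring $C$ is invariant. Its complement in $S^2$ has exactly two components, $U^-(C)\ni0$ and $U^+(C)\ni\infty$.
\end{lem}

\begin{proof}
Let $r=\rho(C)$, and let $W_\varepsilon$ be the component of $\{w\in\cO:|\rho(w)-r|<\varepsilon\}$ that contains $C$. The closures $\overline{W_\varepsilon}$ in $\bar A$ are nested continua. Their intersection is a connected subset of $\rho^{-1}(r)$ containing $C$, so it equals $C$. The function $\rho$ is not constant on $W_\varepsilon$, since otherwise $C=W_\varepsilon$ would be both open and compact. By Lemma \ref{disc}, $W_\varepsilon$ meets every path from $0$ to $\infty$. Letting $\varepsilon\to0$, we see that $C$ separates $0$ from $\infty$.

Let $U^-(C)$ and $U^+(C)$ be the complementary components containing $0$ and $\infty$. Two disjoint continua $C,C'$ that separate $0$ from $\infty$ are nested: up to exchanging them, $\overline{U^-(C)}\subset U^-(C')$. By Lemma \ref{flux} this cannot happen for $C'=h(C)$. Since $h(C)$ is also a ring, $h(C)=C$.

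The remaining components of $S^2\setminus C$ form an invariant open set with compact closure in $A$, so they lie in $\cO$. On each of them $\rho$ is constant by Lemma \ref{disc}, and the constant is $r$ by continuity. Such a component would be contained in $C$, so there is none.
\end{proof}

We write $C<C'$ if $C\subset U^-(C')$. This is a total order on rings. For $C<C'$, the set
\[
V(C,C')=U^+(C)\cap U^-(C')
\]
is an invariant open annulus contained in $\cO$.

By Lemma \ref{inside} there are rings $C_0<C_1$ with $\rho(C_0)\neq\rho(C_1)$. Put
\[
V=V(C_0,C_1),\qquad X=C_0\cup V\cup C_1 .
\]
Then $X$ is an invariant continuum in $\cO$. A component of a level set of $\rho$ that meets $V$ is disjoint from $C_0\cup C_1$, so it stays in $V$. Thus $X$ is a disjoint union of rings.

Replacing $(h,\tau)$ by $(h^{-1},-\tau\circ h^{-1})$ preserves (A1)--(A3). It changes $\rho$ to $-\rho$ almost everywhere on $\cO$, hence everywhere on $\cO$ by continuity. It also does not affect the conclusions we want to prove. So we assume from now on that $\rho(C_0)<\rho(C_1)$.

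\subsection{The convex function}
Collapse each ring in $X$ to a point. This is the monotone--light factorization of $\rho|_X$, so the quotient is a metrizable continuum. Every point other than $C_0$ and $C_1$ separates it. Hence the quotient is an arc, and its order is the order of the rings. The area induces a measure of full support on this arc.

Parametrize this measure by $[0,a]$, where $a=\omega(X)$. A ring $C$ then corresponds to the interval
\[
I(C)=\big[\,\omega(X\cap U^-(C)),\ \omega(X\cap U^-(C))+\omega(C)\,\big],
\]
which may be a single point. These intervals partition $[0,a]$. The function $R\colon[0,a]\to\R$ that equals $\rho(C)$ on $I(C)$ is continuous. An integral of a function of $\rho$ over a union of consecutive rings equals the integral of the same function of $R$ over the corresponding interval.

For $r\in J:=(R(0),R(a))$ define
\begin{equation}\label{Phi}
\Phi(r)=\max_{u\in[0,a]}\int_0^u\big(r-R(v)\big)\,dv ,
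\end{equation}
and let $u(r)$ be the largest maximizer. Every maximizer $u$ lies in $(0,a)$ and satisfies $R(u)=r$. The function $\Phi$ is convex, and $u(r)$ is its right derivative. Since $R(u(r))=r$, this derivative is injective, so $\Phi$ is strictly convex.

Let $C(r)\subset V$ be the ring with $u(r)\in I(C(r))$. Then $\rho=r$ on $C(r)$, and $u(r)$ is the right endpoint of $I(C(r))$.

\subsection{Periodic points and their linking}

\begin{lem}\label{periodic}
If $C$ is a ring and $\rho(C)=p/q$ is a reduced fraction, then $\partial U^-(C)$ contains a point of least period $q$.
\end{lem}

\begin{proof}
By a theorem of Matsumoto \cite{Mts}, if an invariant continuum in $A$ separates $\bar A$ into two domains, then the prime end rotation number of each domain is the rotation number of an invariant probability measure on the continuum. Hence $g=h^q$ fixes a prime end of $U=U^-(C)$.

We now follow Cartwright and Littlewood \cite{CL}. Choose a chain of crosscuts $c_k$ that defines this prime end and converges to a point $z\in\partial U$. Let $D_k$ be the component of $U\setminus c_k$ that does not contain $0$. For large $k$ it has finite area. The sets $D_k$ and $g(D_k)$ intersect, and neither contains $0$. If $c_k$ and $g(c_k)$ were disjoint, one of these sets would therefore contain the other, and the difference would have nonempty interior. This contradicts the preservation of area. So $g(c_k)$ meets $c_k$ for all large $k$, and $g(z)=z$. The least period is $q$ because $\rho(z)=p/q$.
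\end{proof}

Let $g=h^n$, and let $(g_t)_{t\in[0,1]}$ be an isotopy of $\C$ from the identity to $g$ that fixes $0$ and corresponds to the lift $H^n$. For a fixed point $z\in\C$ of $g$ and $w\in\C\setminus\{z\}$, let $d_z(w)$ be the increment of
\[
t\mapsto\tfrac1{2\pi}\arg\big(g_t(w)-g_t(z)\big)
\]
over $[0,1]$. Let $\ell_z$ be the Birkhoff average of $d_z$ under $g$. Then $\ell_z$ is the rotation number of a lift of $g$ on $\C\setminus\{z\}$, and $\ell_0=n\rho$ on $\cO$. For $z\neq0$, the function $d_0-d_z$ extends continuously by $0$ to $\infty$. Hence $\ell_0-\ell_z$ is the rotation number of a lift of $g$ on $S^2\setminus\{0,z\}$, and it vanishes at $\infty$.

For $z\ne0$ the map $g$ is differentiable at $z$. So it extends to the half-open annulus obtained by blowing up $z$ to its circle of directions. The extension has zero entropy. The points of $\cO\setminus\{z\}$ are nonwandering for it and have relatively compact orbits. By Theorem \ref{LT}(1), $\ell_z$ is continuous on $\cO\setminus\{z\}$. Moreover, $d_z$ extends continuously to the blow-up, so it is bounded on $X\setminus\{z\}$.

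\begin{lem}\label{link}
Let $C$ be a ring with $\rho(C)=r$, and let $z\in\partial U^-(C)$ be a fixed point of $g=h^n$. For $w\in\cO\setminus\{z\}$ we have
\[
\ell_z(w)=\begin{cases} nr & \text{if } w\in U^-(C)\cup C,\\ n\rho(w)&\text{if } w\in U^+(C).\end{cases}
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{disc} to the invariant disc $U^-(C)$ in $S^2\setminus\{z,\infty\}$. On $U^-(C)\cap\cO$ it gives $\ell_z=\ell_z(0)=d_0(z)=nr$. Apply it next to $U^+(C)$ in $S^2\setminus\{0,z\}$. On $U^+(C)\cap\cO$ it gives $\ell_0-\ell_z=0$. By continuity, $\ell_z=nr$ on $\partial C\setminus\{z\}$.

The invariant set $\{w\in C\setminus\{z\}:\ell_z(w)\neq nr\}$ is therefore open. Suppose that it has a component $W$. The set $U^-(C)\cup\{z\}$ is connected and disjoint from $W$. By Lemma \ref{disc}, $\ell_0-\ell_z$ is constant on $W$. Since $\ell_0=nr$ on $C$, the function $\ell_z$ is constant on $W$. But $W$ has a boundary point different from $z$, and there $\ell_z=nr$. This is a contradiction.
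\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Take rational numbers $r_*<r$ in $J$. By Lemma \ref{periodic} there are periodic points $z_*\in\partial U^-(C(r_*))$ and $z\in\partial U^-(C(r))$. Choose $n$ such that $g=h^n$ fixes both. Join $z_*$ to $z$ by a polygonal path $\gamma$ in $V$, and consider the loop $\Gamma=g(\gamma)-\gamma$ in $V$. By (A1),
\[
\tau_n(z)-\tau_n(z_*)=\int_\Gamma\lambda .
\]
The winding number $\wind_\Gamma$ is constant on $U^-(C_0)$ and vanishes on $U^+(C_1)$. Stokes' theorem therefore gives
\begin{equation}\label{stokes}
\int_\Gamma\lambda=\kappa\,\wind_\Gamma(0)+\int_X\wind_\Gamma\,\omega,
\qquad \kappa=\int_{\partial D}\lambda+\omega\big(U^-(C_0)\setminus D\big),
\end{equation}
where $D\subset U^-(C_0)$ is a small disc around $0$. The constant $\kappa$ does not depend on $r$ or $r_*$.

For $w\notin\gamma$, let $\Theta(w)$ be the increment of $\frac1{2\pi}\arg(\gamma(s)-w)$ along $\gamma$. This is a bounded function, because $\gamma$ is polygonal. The map $(s,t)\mapsto g_t(\gamma(s))-g_t(w)$ does not vanish on the square, so its argument has zero increment around the boundary. For $w,g(w)\notin\gamma$ this means that
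\[
\wind_\Gamma(g(w))=d_z(w)-d_{z_*}(w)+\Theta(w)-\Theta(g(w)).
\]
At $w=0$ we obtain $\wind_\Gamma(0)=n(r-r_*)$. Now integrate over $X$, and use Birkhoff's ergodic theorem and Lemma \ref{link}:
\begin{align*}
\int_X\wind_\Gamma\,\omega=\int_X(\ell_z-\ell_{z_*})\,\omega
&=n(r-r_*)\,u(r_*)+n\int_{u(r_*)}^{u(r)}\big(r-R(v)\big)\,dv\\
&=n\big(\Phi(r)-\Phi(r_*)\big).
\end{align*}
Substituting in \eqref{stokes}, we find that $\tau_n(z)/n-\kappa r-\Phi(r)$ has the same value $b$ for $r$ and for $r_*$. The function
\[
\beta(r)=b+\kappa r+\Phi(r)
\]
is strictly convex and satisfies the required identity. It does not vanish, since $\tau$ has constant sign and is bounded away from zero on $X$.
\end{proof}

\section{Nondegenerate annulus maps}\label{nondeg}

We keep the assumptions and notation of Section \ref{annulus}.

\begin{thm}\label{flat}
Assume that $1$ is not an eigenvalue of $Dh^n(z)$ whenever $n\geq 1$ and $z\in A$ is a fixed point of $h^n$. Then there are an affine function $\beta_0$ and constants $c,K>0$ with the following property. For every small $\delta>0$, we have $|\beta-\beta_0|\le Ke^{-c/\delta}$ on a subinterval of $J$ of length $\delta$.
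\end{thm}

We use transverse foliations in the following form.

\begin{thm}[Le Calvez \cite{LC05}]\label{foliation}
Let $g$ be a homeomorphism of $S^2$ that has finitely many fixed points and preserves a finite measure of full support. Consider an isotopy from the identity to $g$ that fixes two points $e_-,e_+$. It is homotopic, relative to $e_\pm$, to an isotopy fixing a finite set $Z\supset\{e_-,e_+\}$, such that $S^2\setminus Z$ has an oriented foliation with the following properties. The trajectory of every point of $S^2\setminus Z$ is homotopic in $S^2\setminus Z$, with fixed endpoints, to a path positively transverse to the foliation. Every leaf joins two distinct points of $Z$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{flat}]
Fix a reduced fraction $r_0=p_0/q_0\in J$, and put $g=h^{q_0}$ and $u_0=\lim_{r\uparrow r_0}u(r)$. Then $u_0$ is a maximizer in \eqref{Phi} for $r_0$. Since $R(u(r))=r\ne r_0$, it is the left endpoint of $I(C)$ for a ring $C$ with $\rho(C)=r_0$.

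For $r=r_0-\delta$ put $V_r=V(C(r),C)$ and $\varepsilon=\omega(V_r)=u_0-u(r)$. The maximality of $u_0$ for $r_0$ and of $u(r)$ for $r$ gives
\begin{equation}\label{small}
0\le\int_{V_r}(r_0-\rho)\,\omega\le\delta\varepsilon .
\end{equation}
On $[r,r_0]$, the function $\Phi$ differs from $\Phi(r_0)+u_0(\,\cdot\,-r_0)$ by at most $\delta\varepsilon$. So it suffices to prove that $\varepsilon\le Ke^{-c/\delta}$.

\emph{Step 1: fixed points.} By nondegeneracy, $g$ has finitely many fixed points in $X$. Let $z$ be one that lies on $\partial U^-(C)$. By Lemma \ref{link}, $\ell_z=p_0$ on $U^-(C)\cap\cO$. This set accumulates on the circle of directions at $z$. By Theorem \ref{LT}(1), the map induced on that circle has integer rotation number. So $Dg(z)$ has a positive eigenvalue. This eigenvalue is not $1$, and the determinant is $1$, so $z$ is a hyperbolic saddle.

Choose small disjoint open neighbourhoods of these saddles, none of which meets the image of another, and let $B$ be their union. There are $K_1>0$ and $\theta<1$ such that
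\begin{equation}\label{stay}
\omega\Big(\bigcap_{i=0}^kg^{-i}(B)\Big)\le K_1\theta^k \qquad\text{for all }k\geq 0.
\end{equation}
The sets $\overline{V_r}$ shrink to a subset of $\partial U^-(C)$ as $r\uparrow r_0$. Fix $r_1<r_0$ such that all fixed points of $g$ in $\overline{V_{r_1}}$ lie on $\partial U^-(C)$. Put $Q=\overline{V_{r_1}}\setminus B$, and assume that $r\in(r_1,r_0)$.

\emph{Step 2: crossings of a leaf.} Compactify $V$ to a sphere by adding its lower end $e_-$ and its upper end $e_+$. Apply Theorem \ref{foliation} to an isotopy that corresponds to the lift $H^{q_0}-p_0$. Let $\phi$ be a leaf, with endpoints $a,b\in Z$. Let $m_\phi(w)\geq 0$ be the number of times at which the transverse path from $w$ to $g(w)$ meets $\phi$, not counting the final time. This number does not depend on the choice of path, since all crossings have the same sign. We claim that
\begin{equation}\label{cross}
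\int_{V_r}m_\phi\,\omega\le q_0\,\delta\varepsilon .
\end{equation}

Let $w\in V_r$ be recurrent, with $g^{n_k}(w)\to w$. Close up the first $n_k$ steps of its trajectory by a short arc, and call the resulting loop $\Gamma_k$. Up to a bounded error, $\sum_{i<n_k}m_\phi(g^i(w))$ is the winding number of $\Gamma_k$ in the annulus $S^2\setminus\{a,b\}$, suitably oriented. Consider the invariant open discs
\[
D^-=(V\cap U^-(C))\cup\{e_-\},\qquad D^+=(V\cap U^+(C(r)))\cup\{e_+\}.
\]
They cover the sphere and intersect in $V_r$, so each point of $Z$ lies in exactly one of them.

Suppose that two points of $Z$ lie outside $D^-$. The isotopy fixes $e_-\in D^-$. So on the annulus bounded by these two points, the lift of $g$ preserves each lift of $D^-$, and $\Gamma_k$ has winding number zero there. The same holds for $D^+$.

Winding numbers about pairs of points are additive. It follows that the winding number of $\Gamma_k$ about $(a,b)$ is zero if $a$ and $b$ lie in the same disc $D^\pm$. Otherwise it equals the winding number about $(e_-,e_+)$, up to a sign that depends only on $\phi$. The latter number, divided by $n_k$, tends to $q_0(\rho(w)-r_0)$. Now \eqref{cross} follows from \eqref{small} and Birkhoff's ergodic theorem.

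\emph{Step 3: the area estimate.} Let $w\notin Z$. Its transverse path crosses a leaf $\phi$ that contains neither $w$ nor $g(w)$, and then $m_\phi\ge1$ near $w$. The set $Q$ is compact, disjoint from $Z$, and independent of $r$. So finitely many leaves suffice to cover $Q$ in this way, and \eqref{cross} gives $\omega(V_r\cap Q)\le K_2\delta\varepsilon$ with $K_2$ independent of $r$.

A point of $V_r$ either stays in $B$ at all times $0,\dots,k$, or it lies in $V_r\cap Q$ at one of these times. By \eqref{stay},
\[
\varepsilon\le K_1\theta^k+(k+1)K_2\,\delta\varepsilon .
\]
Taking $k+1=\lfloor 1/(2K_2\delta)\rfloor$ gives $\varepsilon\le 2K_1\theta^k\le Ke^{-c/\delta}$.
\end{proof}

\section{Values of a convex function on the lattice}\label{lattice}

Let $\beta$ be a positive function on an open interval $J$, strictly convex or strictly concave. Put $B(p,q)=q\beta(p/q)$ for $q>0$ and $p/q\in J$. Let $\nu(t)$ be the number of distinct values of $B$ on coprime pairs $(p,q)$ with $q\le t$.

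\begin{lem}\label{count}
\begin{enumerate}
\item There is $c>0$ such that $\nu(t)\ge ct^{8/5}$ for large $t$.
\item If $\beta$ is bounded away from zero and satisfies the conclusion of Theorem \ref{flat}, then there is $c>0$ such that $\nu(t)\ge ct^2/\log t$ for large $t$.
\item For every $\varepsilon>0$ and all large $t$, the interval $[t,t+\varepsilon]$ contains a value of $B$ at an integer point.
\end{enumerate}
\end{lem}

\begin{proof}
By M\"obius inversion, the number of reduced fractions with denominator at most $t$ in an interval $J'$ is
\begin{equation}\label{farey}
\tfrac3{\pi^2}|J'|\,t^2+O(t\log t),
\end{equation}
uniformly in $J'$. Also, no level set of $B$ contains three collinear points, because $\beta$ agrees with an affine function at no more than two points.

(1) Shrink $J$ to a small compact interval around a point $r_0$. The level set $\{B=v\}$ is $v\Gamma$, where $\Gamma=\{(r,1)/\beta(r):r\in J\}$. The function $(r-r_0)/\beta(r)$ is strictly increasing on $J$. So in the linear coordinates $(x,y)=(p-r_0q,q)$, the curve $\Gamma$ is the graph of a continuous function $\varphi$. No three of its points are collinear, so $\varphi$ is strictly convex or strictly concave. In particular, $\Gamma$ has finite length and total turning at most $\pi$.

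Order each level curve by $x$. We claim that an ordered triple of points on a level curve is determined by its two edge vectors. Two triples with the same edge vectors rescale to triples on $\Gamma$ with abscissae $x_1<x_2<x_3$ and $x_i'=kx_i+s$, where $k>0$ is the ratio of the two levels. Corresponding chords have equal slopes, and the slope of a chord of $\varphi$ is strictly monotone in each endpoint. Put $d_i=x_i'-x_i$. It follows that either $d_1d_2<0$ or $d_1=d_2=0$, and likewise for $d_2,d_3$. As $d_i$ is monotone in $i$, all $d_i$ vanish. So $k=1$ and the triples coincide.

By \eqref{farey} there are $N\ge c_1t^2$ coprime pairs with $q\le t$. They lie on $\nu=\nu(t)$ level curves, each of length $O(t)$. We may assume that $\nu\le N/4$. Then at least $N-2\nu\ge N/2$ triples of these points are consecutive on a level curve.

Summed over these triples, the lengths of the edge vectors $e,e'$ add up to $O(t\nu)$, and the angles between $e$ and $e'$ add up to at most $\pi\nu$. Hence at least $N/4$ triples satisfy
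\[
|e|,|e'|\le M:=K t\nu/N,\qquad 0<\angle(e,e')\le\alpha:=8\pi\nu/N ,
\]
for a constant $K$. There are at most $9M^2$ possible vectors $e$. Given $e$, let $e_0$ be the primitive vector in its direction. The nonzero integer $\det(e_0,e')$ takes at most $2|e_0|M\alpha$ values, and each value allows at most $3M/|e_0|$ vectors $e'$. By the claim, $N/4\le54M^4\alpha$. This gives $\nu^5\ge c_2N^6/t^4\ge c_3t^8$.

(2) Choose $\delta=c/(3\log t)$, with $c$ as in Theorem \ref{flat}. Then $|\beta-\beta_0|\le Kt^{-3}$ on an interval $J'$ of length $\delta$. Consider the integer points with $p/q\in J'$ and $0<q\le t$. At these points, $B$ differs from the nonzero linear form $q\beta_0(p/q)$ by at most $Kt^{-2}$.

Three such points with the same value of $B$ therefore lie in a strip of width $O(t^{-2})$, at mutual distance $O(t)$. For large $t$ they span a triangle of area less than $1/2$. So they are collinear, which is impossible. Each value is thus taken at most twice, and \eqref{farey} gives the bound.

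(3) The curve $\Gamma$ has a tangent at all but countably many points, and different points have different tangent directions. So there is a point $\xi$ in the interior of $\Gamma$ at which $B$ is differentiable and the kernel of $dB_\xi$ has irrational slope. By Kronecker's theorem there is $K>0$ such that, for every $s$, some integer point $m$ satisfies $|m-s\xi|\le K$ and $|dB_\xi(m-s\xi)|<\varepsilon/4$. By homogeneity,
\[
B(m)=s+dB_\xi(m-s\xi)+o(1)\qquad\text{as } s\to\infty.
\]
Take $s=t+\varepsilon/2$.
\end{proof}

\section{Periods in a horseshoe}\label{horse}

\begin{thm}\label{positive}
If a Reeb flow on a closed three-manifold has positive topological entropy, then $L^t(\lambda)\ge ct^2$ for some $c>0$ and all large $t$. Moreover, statement (3) of Theorem \ref{main} holds.
\end{thm}

\begin{proof}
By Katok's theorem \cite{Kat}, in its version for flows \cite{LY}, there is a hyperbolic periodic orbit with a transverse homoclinic orbit. Choose a small transverse disc $D$ that meets the periodic orbit only at a point $o$. By the Smale--Birkhoff theorem, an iterate $g$ of the return map to $D$ has a hyperbolic set conjugate to the full shift on $\{0,1\}^\Z$, with $o$ corresponding to the zero sequence.

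The return time $\tau$ of $g$ satisfies $g^*\lambda-\lambda=d\tau$. There is $\theta<1$ such that $\tau$ varies by $O(\theta^k)$ among sequences that agree on $[-k,k]$. Put $T=\tau(o)$, and let $\mu>1$ and $\mu^{-1}$ be the moduli of the eigenvalues of $Dg(o)$.

For a finite set $E\subset\Z$, let $x_E$ be the point whose ones are at the positions in $E$. Define
\[
a(E)=\sum_{n\in\Z}\big(\tau(g^n(x_E))-T\big),\qquad a_0=a(\{0\}).
\]
Consider an $N$-periodic sequence that consists of translates of $E_1,\dots,E_m$, separated cyclically by at least $k$ zeros. Cutting it at the midpoints of the gaps shows that the corresponding Reeb orbit has a period
\begin{equation}\label{clusters}
NT+\sum_{j=1}^ma(E_j)+O(m\theta^{k/2}).
\end{equation}

We now estimate $\delta_i=a(\{-i,i\})-2a_0$. This is the classical computation of the temporal distance of a contact flow, compare \cite{Liv}. If $x$ and $y$ are joined by an arc of a local stable manifold, then integrating $(g^n)^*\lambda-\lambda$ along this arc and letting $n\to\infty$ gives
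\[
\sum_{n\ge0}\big(\tau(g^ny)-\tau(g^nx)\big)=-\int_x^y\lambda .
\]
Along a local unstable arc, the corresponding sum over $n<0$ equals $\int_x^y\lambda$. Hence $\delta_i$ is the integral of $\lambda$ around the rectangle with corners $o$, $x_{\{-i\}}$, $x_{\{-i,i\}}$, $x_{\{i\}}$ and with stable and unstable sides. The two sides at $o$ have length comparable to $\mu^{-i}$. As $i\to\infty$, the directions of all four sides converge to the eigendirections at $o$. By Stokes' theorem, $|\delta_i|$ is comparable to $\mu^{-2i}$ for large $i$.

Choose $i_0$ so large that $|\delta_i|<T/4$ and $|\delta_{i+i_0}|\le|\delta_i|/4$ for all $i\ge i_0$. Let $\eta>0$ be small and $N$ large, and let $i\le\eta N$ be a positive multiple of $i_0$. By \eqref{clusters}, the $N$-periodic sequence with the single cluster $\{-i,i\}$ gives a period that differs from $NT+2a_0+\delta_i$ by at most $|\delta_i|/4$. These periods are distinct for distinct pairs $(N,i)$, and at least $ct^2$ of them are at most $t$.

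They are also minimal periods. Indeed, each of these orbits leaves a fixed neighbourhood of the orbit of $o$, and it does so only within a time interval shorter than half of the period. So it is not multiply covered.

Finally, given $\varepsilon>0$, choose $i$ with $0<|\delta_i|<\varepsilon/2$, and choose $m$ with $m|\delta_i|\ge T$. For $0\le j\le m$, use $j$ clusters $\{-i,i\}$ and $2(m-j)$ clusters $\{0\}$, spread out evenly. By \eqref{clusters} we obtain periods $NT+2ma_0+j\delta_i+o(1)$ as $N\to\infty$. They meet every interval $[t,t+\varepsilon]$ with $t$ large.
\end{proof}

\section{Main theorem}\label{final}

A \emph{Birkhoff section} is an immersed compact surface with the following properties. Its boundary covers finitely many periodic orbits. Its interior is embedded in the complement of these orbits and is transverse to the flow. Every orbit segment of some fixed duration meets the surface. Each component of a Birkhoff section is again a Birkhoff section. We need two more results from the literature.

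\begin{thm}[\cite{Bir}]\label{section}
Every Reeb flow on a closed three-manifold has a Birkhoff section.
\end{thm}

\begin{thm}[Le Calvez \cite{LC06}, after Franks--Handel \cite{FH1}]\label{hamiltonian}
Let $g$ be the time-one map of an isotopy of a closed oriented surface that starts at the identity. Assume that $g$ preserves a probability measure of full support whose rotation vector is zero. If the surface is a sphere, assume also that $g$ has at least three fixed points. Then $g$ is the identity, or it has periodic points of arbitrarily large least period.
\end{thm}

For the next two lemmas, let $(Y,\lambda)$ satisfy the hypothesis of Theorem \ref{main}, and assume that the flow has zero topological entropy. Let $S$ be the interior of a connected Birkhoff section, and let $f\colon S\to S$ be the first return map.

The form $d\lambda$ is an area form of finite total area on $S$. The return time is positive and bounded, and its differential is $f^*\lambda-\lambda$. By Abramov's formula, $f$ has zero entropy. Periodic orbits of $f$ correspond to the simple Reeb orbits that do not lie in the boundary of the section.

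\begin{lem}\label{twist}
There are a finite invariant set $P\subset S$ and $m\ge1$ with the following properties. The surface $S\setminus P$ has negative Euler characteristic. On this surface, $f^m$ is isotopic to a nonempty product of nonzero powers of Dehn twists, along disjoint, pairwise non-isotopic, essential and non-peripheral curves.
\end{lem}

\begin{proof}
Let $P$ be a finite invariant set with $\chi(S\setminus P)<0$. The mapping class of $f$ on $S\setminus P$ has no pseudo-Anosov component. Otherwise the extension of $f$ to the closed surface obtained by filling in the punctures would have positive topological entropy (see \cite{Boy}). It would then have an ergodic measure of positive entropy, and such a measure gives no mass to the punctures. By the Nielsen--Thurston classification \cite{FM}, it therefore suffices to find $P$ for which the mapping class has infinite order.

Since there are at least three simple Reeb orbits, there is a finite invariant set $P_0$ such that $S_0=S\setminus P_0$ has negative Euler characteristic. If the class of $f$ on $S_0$ has infinite order, we are done. Otherwise some power $g$ of $f$ is isotopic to the identity on $S_0$. We have $g\neq\mathrm{id}$, because the flow has a non-periodic orbit.

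Extend the isotopy to the closed surface obtained by filling in the punctures. The area swept out by a loop $c\subset S_0$ is $\int_c(g^*\lambda-\lambda)=0$, so the rotation vector of the area vanishes. In genus zero there are at least three punctures, and all are fixed. By Theorem \ref{hamiltonian}, $g$ has a periodic point $x\in S_0$ that is not fixed.

Let $P$ be the union of $P_0$ and the $f$-orbit of $x$. The class of $g$ on $S\setminus P$ is nontrivial, since it moves the puncture $x$, and it becomes trivial on $S_0$. By the Birman exact sequence it belongs to a braid group of $S_0$. This group is torsion-free, so the class has infinite order.
\end{proof}

\begin{lem}\label{cover}
Let $c$ be one of the curves in Lemma \ref{twist}, and let $A\to S\setminus P$ be the annular cover associated with $c$. Then a lift of $g=f^m$ to $A$ extends to a homeomorphism $h$ of a closed annulus that satisfies (A1)--(A3). Here $\tau>0$ is the lift of the return time of $g$.
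\end{lem}

\begin{proof}
Give $S\setminus P$ a complete hyperbolic metric of finite area. Write $A=\mathbb H/\langle T\rangle$, where $T$ is the deck transformation corresponding to $c$. Adding the circle at infinity, minus the two fixed points of $T$, compactifies $A$ to a closed annulus $\bar A$. Lifts of homeomorphisms of $S\setminus P$ extend continuously to the circle at infinity, and the extension does not change along a lifted isotopy \cite{CC}.

Let $k\ne0$ be the exponent of the twist along $c$. The product of twists has a lift to $\mathbb H$ that commutes with $T$. We can choose it to be the identity on the region adjacent to one side of the collar around the axis of $T$, and $T^{\pm k}$ on the region adjacent to the other side. Each of these regions accumulates on the corresponding open arc at infinity. So the boundary rotation numbers differ by $|k|$. Lifting the isotopy, we obtain a lift $h$ of $g$ that is isotopic to the identity and satisfies (A3).

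Property (A1) is inherited from $S$. An ergodic measure of $h$ is carried either by a boundary circle or by $A$. In the first case it has zero entropy. In the second case it projects to an invariant measure of $g$ under a map with countable fibres, which preserves entropy. This proves (A2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the flow has positive topological entropy, apply Theorem \ref{positive}. Otherwise, apply Theorem \ref{formula} to the map $h$ of Lemma \ref{cover}. The function $\beta$ is positive, and it is bounded and bounded away from zero because $\tau$ is so on $X$.

For each reduced fraction $p/q\in J$ we obtain a point $z\in X$ of least period $q$. It projects to a periodic Reeb orbit that has $B(p,q)=q\beta(p/q)$ as a period. Multiples of periods are periods, so Lemma \ref{count}(3) proves statement (3).

Since $X$ is compact, the covering map is at most $K$-to-one on $X$, for some $K$. The projection of $z$ therefore has least period at least $q/K$ under $g$, and hence also under $f$. It follows that $B(p,q)$ is $d$ times the minimal period of the Reeb orbit, for an integer $d\le mK$. So each minimal period accounts for at most $mK$ values of $B$, and
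\[
L^{t\sup\beta}(\lambda)\ge\frac{\nu(t)}{mK}.
\]
Statement (1) now follows from Lemma \ref{count}(1). If $\lambda$ is nondegenerate, then $h$ satisfies the hypothesis of Theorem \ref{flat}, and statement (2) follows from Lemma \ref{count}(2).
\end{proof}

\begin{rem}\label{orbits}
The proof also gives at least $ct^2$ simple periodic orbits of period at most $t$, whether or not $\lambda$ is degenerate. In positive entropy this follows from Theorem \ref{positive}. In zero entropy, different fractions $p/q$ give different orbits of $h$ in $X$, and at most $mK$ of these project to the same Reeb orbit. So the bound follows from \eqref{farey}.
\end{rem}

\begin{proof}[Proof of Corollary \ref{surfaces}]
The geodesic flow is the Reeb flow of the Hilbert form on the unit tangent bundle, which is connected. Its minimal periods are the lengths of the prime closed geodesics. There are infinitely many closed geodesics: on $S^2$ and $\R P^2$ by \cite{Alb}, and on the other surfaces by minimizing in free homotopy classes. So Theorem \ref{main} applies. Finally, a closed connected Riemannian surface with all geodesics closed is a sphere or a projective plane, and it is Zoll by \cite{GrGr,Pri}.
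\end{proof}

\end{document}
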